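\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bb}{\boldsymbol}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tn}[1]{{|\kern-0.25ex|\kern-0.25ex|#1|\kern-0.25ex|\kern-0.25ex|}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Steady flow along a semi-infinite cylinder]{On the steady Navier--Stokes flow along a semi-infinite cylinder and the logarithmic law of skin friction}
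\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a uniform stream of viscous incompressible fluid in $\R^3$ which meets a body of revolution followed by a semi-infinite circular cylinder. We show that the steady Navier--Stokes equations with the no-slip condition have a solution when the cylinder is sufficiently thin. The Reynolds number of the body in front is arbitrary. The solution has infinite drag and infinite Dirichlet integral, and we determine its profile at large distance. As an application, we prove for this flow the two-term skin friction law which Stewartson and Glauert--Lighthill derived formally in 1955.
\end{abstract}
\maketitle

\section{Introduction}

We consider a viscous incompressible fluid which streams steadily along a rigid obstacle of infinite length. The obstacle consists of a bounded body of revolution, the \emph{nose}, and of a coaxial circular cylinder of radius $a$, the \emph{tail}, which extends downstream to infinity. This is the usual model of a needle, of a towed cable, or of a body mounted on a sting. Let $U$ be the speed of the stream and $\nu$ the kinematic viscosity. If velocities are measured in units of $U$ and lengths in units of $\nu/U$, the radius of the tail becomes the Reynolds number $\ep=Ua/\nu$.

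Write $x=(x',z)\in\R^2\times\R$, $r=|x'|$ and $\bb e=(0,0,1)$. The nose $\mathcal B$ is the closure of a bounded connected Lipschitz domain which is invariant under rotations about the $z$-axis. We assume that $\mathcal B$ contains the point $x_*=(0,0,2)$, this choice of origin being convenient later, and we set
\[
\mathcal C_\ep=\{r\le\ep,\ z\ge2\},\qquad K_\ep=\mathcal B\cup\mathcal C_\ep,\qquad \Omega_\ep=\R^3\setminus K_\ep .
\]
The velocity $\bb u$ and the pressure $p$ have to satisfy
\begin{equation}\label{NS}
\left\{\begin{aligned}
&-\Delta\bb u+\bb u\cdot\nabla\bb u+\nabla p=\bb0,\quad \Div\bb u=0\quad\text{in }\Omega_\ep,\\
&\bb u=\bb0\quad\text{on }K_\ep,\\
&\bb u\to\bb e\quad\text{as }|x|\to\infty\text{ in }\{r^2\ge cz\},\ \text{for every }c>0 .
\end{aligned}\right.
\end{equation}

For a bounded obstacle the problem is well understood. Leray \cite{Le33} constructed a solution with $\nabla\bb u\in L^2$ at every Reynolds number. Finn \cite{Fi65} and Babenko \cite{Ba73} proved that it has a paraboloidal wake, and Farwig \cite{Fa92} developed a theory in spaces whose weights are adapted to this wake. Korobkov--Pileckas--Russo \cite{KPR} treated axisymmetric obstacles with arbitrary fluxes. We refer to \cite{Ga11} for a full account. All these solutions have finite Dirichlet integral, whereas a solution of \eqref{NS} cannot. Indeed, $\nabla\bb u\in L^2(\R^3)$ implies that $\bb u-\bb c\in L^6(\R^3)$ for a constant $\bb c$. The tail has infinite volume, so $\bb c=\bb0$, contrary to the condition at infinity.

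The expected behavior of the flow has long been known from boundary layer theory. Far downstream the layer is much thicker than the cylinder, and there is no similarity solution. Stewartson \cite{St55} and Glauert--Lighthill \cite{GL55} expanded the solution of the axisymmetric Prandtl equations in inverse powers of a logarithm. For the normalized skin friction $\tau(z)=\ep\,\partial_r(\bb u\cdot\bb e)|_{r=\ep}$ their series begins with
\begin{equation}\label{GL}
\tau(z)=\frac{2}{\log(4z/\ep^2)}+\frac{2\gamma}{\log^2(4z/\ep^2)}+o\Big(\frac1{\log^2z}\Big),\qquad z\to\infty,
\end{equation}
where $\gamma$ is Euler's constant.

The rigorous theory of steady boundary layers concerns other configurations. In two dimensions, G\'erard-Varet--Maekawa \cite{GM19} treated shear layers which are periodic in the stream direction, Guo--Iyer \cite{GI23} justified the Prandtl expansion on a short interval, and Iyer--Masmoudi \cite{IM} justified it up to downstream infinity. Recently Guo--Li--Ma--Zhang \cite{GLMZ} treated axisymmetric flows inside a pipe of finite length. In these works the flow is periodic or enters through an inflow section, so that no leading edge is present. Outside a cylinder which is infinite in both directions, Higaki--Horiuchi \cite{HH} constructed steady flows which are independent of $z$. To our knowledge, no existence theorem for \eqref{NS} is available, even for the bare cylinder at small Reynolds number, and \eqref{GL} has not been proved for a Navier--Stokes flow. The aim of this paper is to establish both when the tail is thin.

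\subsection{Notations}
Bold letters denote vector fields. A field is called \emph{meridional} if it has the form $\bb v=v^r(r,z)\bb e_r+v^z(r,z)\bb e$. Superscripts $r,z$ denote components, subscripts $r,z$ denote derivatives, and $\nabla',\Delta'$ act in $x'$. We write $\|\cdot\|$ for the norm of $L^2(\R^3)$, $B_R=\{|x|<R\}$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and
\[
\ft(\bb u,\bb v,\bb\psi)=\int_{\R^3}(\bb u\cdot\nabla\bb v)\cdot\bb\psi\dd x .
\]
We fix a smooth function $\theta:\R\to[0,1]$ with $\theta=0$ on $(-\infty,0]$ and $\theta=1$ on $[1,\infty)$. We put $\ell=\log(1/\ep)$, $\delta=\ell^{-1/2}$, and for $z>0$
\[
\eta=\frac{r^2}{4z},\qquad E(\eta)=\int_\eta^\infty e^{-s}\frac{\mathrm ds}s,\qquad \Lambda(z)=E\Big(\frac{\ep^2}{4z}\Big).
\]
Recall that $E(\eta)=-\log\eta-\gamma+O(\eta)$ as $\eta\to0$ and that $E(\eta)\le e^{-\eta}\log(1+1/\eta)$. In particular $\Lambda=2\ell+\log z+O(1)$ for $z\ge1$.

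For an axisymmetric function $k$ and a meridional field $\bb v$ we define
\[
\A k=\int_0^1k(tx',z)\,t\dd t=\frac1{r^2}\int_0^rk\,s\dd s,\qquad \A\bb v=\A v^z .
\]
By Minkowski's inequality, $\A$ has norm at most $1$ on $L^2$ of the plane and of every disc centered at $x'=0$. If $\bb v$ is solenoidal, then $r^2\A\bb v$ is its Stokes stream function, so that
\begin{equation}\label{stream}
\bb v=\curl(\A\bb v\;\bb e\times x),\qquad v^r=-r\,\partial_z\A\bb v .
\end{equation}
For such a field and a smooth axisymmetric function $c$, we multiply the stream function by $c$ and obtain the solenoidal field
\begin{equation}\label{T}
T_c\bb v=\curl(c\,\A\bb v\;\bb e\times x)=c\,\bb v+\A\bb v\,(rc_r\bb e-rc_z\bb e_r).
\end{equation}
Clearly $\A T_c\bb v=c\,\A\bb v$ and $T_cT_{\tilde c}=T_{c\tilde c}$.

\subsection{Main results}
The nose enters only through the classical Leray--Hopf cut-off \cite{Ho41}, see also \cite[Sections III.6 and IX.4]{Ga11}. There is a function $\sigma\in C_0^\infty(\R^3)$, equal to $1$ near $\mathcal B$, such that $\bb G=\frac12\curl(\sigma\,\bb e\times x)$ satisfies
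\begin{equation}\label{Hopf}
|\ft(\bb v,\bb G,\bb v)|\le\tfrac12\|\nabla\bb v\|^2\quad\text{for all solenoidal }\bb v\in C_0^\infty(\R^3\setminus\mathcal B).
\end{equation}
Averaging over rotations preserves \eqref{Hopf}, so we take $\sigma$ axisymmetric. Then $\bb G=T_\sigma\bb e$. We fix $R_0\ge4$ with $\operatorname{supp}\sigma\subset B_{R_0}$. Unless stated otherwise, the constants $C$ and those implied in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $\sigma$, and $\ep$ is small in terms of $\sigma$.

\begin{theorem}\label{TH1}
For every nose $\mathcal B$ there is $\ep_0>0$, depending only on $\sigma$, such that for $0<\ep\le\ep_0$ problem \eqref{NS} has a solution with meridional velocity $\bb u\in H^1_{\rm loc}(\R^3)$. It is smooth in $\Omega_\ep$, and up to the wall of the tail outside $\overline{B_{R_0}}$.
\end{theorem}

\begin{theorem}\label{TH2}
The solution constructed in Theorem \ref{TH1} satisfies
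\begin{equation}\label{profile}
\bb u(x)=\Big(1-\frac{E(r^2/4z)}{E(\ep^2/4z)}\Big)\bb e+o\Big(\frac1{\log|x|}\Big)\quad\text{uniformly as }|x|\to\infty\text{ in }\Omega_\ep,
\end{equation}
where the quotient is understood to be zero for $z\le0$. Its skin friction obeys \eqref{GL}. In particular, the friction drag of the part $R_0<z<Z$ of the tail equals $(4\pi+o(1))Z/\log Z$ as $Z\to\infty$.
\end{theorem}

For an obstacle of fixed shape in a slow stream, these theorems give the following.

\begin{corollary}\label{Cor}
Let $\mathcal B_0\ni0$ be the closure of a bounded connected Lipschitz domain of revolution. For all sufficiently small Reynolds numbers $\ep$, the conclusions of Theorems \ref{TH1} and \ref{TH2} hold for the obstacle $x_*+\ep\,(\mathcal B_0\cup\{r\le1,\,z\ge0\})$. This includes the bare semi-infinite cylinder.
\end{corollary}

\begin{remark}\rm
In Theorem \ref{TH1} the nose may be arbitrarily large in viscous units, and no assumption is made on the flow near it. We do not prove uniqueness, and we do not treat thick tails or noses without rotational symmetry.
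\end{remark}

Let us sketch the proof. We look for $\bb u=\bb W+\bb v$, where $\bb W$ carries the infinite Dirichlet integral and $\nabla\bb v\in L^2$. The error made by $\bb W$ must then be smaller than the natural size of the terms by a power of $z$, which no partial sum of the logarithmic series achieves. We therefore solve the Prandtl equations exactly, except in a region $r\lesssim z^{1/5}$ where we switch off the nonlinearity. The resulting equation is uniformly parabolic, and the error is still acceptable.

Let $w$ denote the axial velocity of this boundary layer. The linearization around $\bb W$ is not a small perturbation of the Oseen operator, because at a fixed distance from the tail $w$ tends to zero as $z\to\infty$. We keep a model $b$ of this degenerate drift in the principal part. Moreover, the Dirichlet norm does not control the term $v^rw_r\,\bb e$. By \eqref{stream}, however, this term contains a $z$-derivative, and so it is small in a space which also controls half a derivative in $z$. We obtain the half derivative by testing with the Hilbert transform in $z$. This device was introduced by Kaplan \cite{Ka66} for parabolic equations. Here the Hilbert transform does not preserve the boundary condition, so we apply it separately inside and outside a paraboloid around the tail. Finally, the nonlinear term is sublinear in the half derivative once the Dirichlet norm is bounded. This allows us to use \eqref{Hopf} and the Leray--Schauder degree for a large nose.

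The paper is organized as follows. Section 2 solves the boundary layer problem, and Section 3 the Oseen problem with degenerate drift. In Section 4 we construct $\bb W$ and study the linearization around it. The main results are proved in Section 5. The auxiliary inequalities are collected in Section 6.

\section{The boundary layer problem on the cylinder}

If the axial velocity is $w=1-h$, the radial velocity given by incompressibility is $r\A h_z$. The Prandtl equation then reads
\[
h_z-\Delta'h=\NN(h,h),\qquad \NN(h,k)=h\,k_z-rh_r\,\A k_z .
\]
For $z\ge1$ we set
\[
h^0=\min\{1,E(\eta)/\Lambda\},\qquad \varrho=\theta(10-15h^0).
\]
Thus $h^0=1$ exactly for $r\le\ep$. Moreover $\varrho=1$ where $h^0\le\frac35$, and $\varrho=0$ where $h^0\ge\frac23$.

\begin{proposition}\label{P-h}
There is an axisymmetric Lipschitz function $h$ on $\R^3$ with $h=0$ for $z\le1$, $h=1$ on $\mathcal C_\ep$ and $|h|+|h_z|\lesssim1$, such that
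\begin{equation}\label{h-eq}
h_z-\Delta'h=\varrho\,\NN(h,h)\qquad\text{for }r>\ep,\ z>3.
\end{equation}
For $z\ge1$ it satisfies
\begin{align}
&|z^k\partial_z^kh|\lesssim\Lambda^{-1}(1+E(\eta))e^{-\eta/8},\qquad 0\le k\le3,\label{h1}\\
&|rh_r|+|z\partial_z(rh_r)|+\bb 1_{\{z\ge2\}}|zh_z|\lesssim\Lambda^{-1}e^{-\eta/8}.\label{h2}
\end{align}
Moreover, there is a function $\omega(z)\lesssim1$ which tends to zero as $z\to\infty$, such that for $z\ge2$
\begin{equation}\label{h3}
|h-h^0|\le\omega\Lambda^{-1}e^{-\eta/8},\qquad \ep\,|(h-h^0)_r(\ep+,z)|\le\omega\Lambda^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
For $r>\ep$ we have $rh^0_r=-2e^{-\eta}/\Lambda$ and $zh^0_z=(e^{-\eta}-e^{-\ep^2/4z}h^0)/\Lambda$. Since $h^0\lesssim e^{-\eta}$, induction gives
\begin{equation}\label{h0}
|z^k\partial_z^k(rh^0_r)|+|z^{k+1}\partial_z^{k+1}h^0|\lesssim\Lambda^{-1}e^{-\eta/2},\qquad0\le k\le4 .
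\end{equation}
Put $\alpha=1-\varrho h^0\in[\frac13,1]$. By \eqref{h0}, $z^k\partial_z^k\alpha$ and $z^k\partial_z^k\varrho$ are $O(1/\ell)$ for $1\le k\le4$.

We work with axisymmetric functions on $\{r>\ep,\ z>1\}$ which vanish for $z\le2$, and we extend them by zero to $\R^3$. With $\mu=\Lambda^2e^{\eta/4}$, let $Y$ and $X$ be the spaces normed by
\begin{gather*}
\|F\|_Y^2=\sum_{k=0}^4\int_{r>\ep}\mu\,|z^k\partial_z^kF|^2\dd x,\\
\|g\|_X=\|g_z\|_Y+\|\Delta'g\|_Y+\|z^{-1/2}g_r\|_Y+\|z^{-1}g\|_Y,
\end{gather*}
where the elements of $X$ also vanish at $r=\ep$.

\smallskip
\noindent\textbf{Step 1. The linear problem.}
We claim that for $F\in Y$ the equation $\alpha g_z-\Delta'g=F$ has a unique solution $g\in X$, and that $\|g\|_X\lesssim\|F\|_Y$. Uniqueness follows from the unweighted energy inequality. For existence, solve the equation on $\ep<r<R$ with Dirichlet conditions. It suffices to prove the estimate uniformly in $R$. We have $|\nabla'\mu|=\frac14\mu\sqrt{\eta/z}$ and
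\[
-\partial_z\Big(\frac{\alpha\mu}z\Big)=\frac{\alpha\mu}{z^2}\Big(1+\frac\eta4+O(\ell^{-1})\Big),\qquad
-\mu_z=\frac\mu z\Big(\frac\eta4+O(\ell^{-1})\Big).
\]
Multiply the equation by $\mu g/z$ and integrate over $z<Z$. The term at $z=Z$ is nonnegative, and the cross term is absorbed because
\[
\tfrac14\sqrt{\eta/z}\,|gg_r|\le\tfrac12g_r^2+\tfrac1{32}\tfrac\eta zg^2,\qquad \tfrac1{32}<\tfrac\alpha8 .
\]
Hence $\int\mu(z^{-2}g^2+z^{-1}g_r^2)\lesssim\int\mu F^2$. Next multiply by $\mu g_z$ and use
\[
\tfrac14\sqrt{\eta/z}\,|g_zg_r|\le\tfrac18g_z^2+\tfrac18\tfrac\eta zg_r^2 .
\]
This gives $\int\mu g_z^2\lesssim\int\mu F^2$, and the equation gives the same bound for $\Delta'g$. Finally, $g_k=z^k\partial_z^kg$ satisfies the same boundary conditions and
\[
\alpha\,\partial_zg_k-\Delta'g_k=z^k\partial_z^kF+O\Big(\sum_{j<k}|z^j\partial_z^jg_z|\Big).
\]
The claim follows by induction on $k$.

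\smallskip
\noindent\textbf{Step 2. Pointwise bounds in $X$.}
For $g\in X$ let $n_k(z)=\sqrt z\,\|e^{\eta/8}\Delta'g_k(\cdot,z)\|_{L^2(r>\ep)}$. Since $e^{\eta/4}$ decreases in $z$, the fundamental theorem of calculus gives $n_k^2(z)\lesssim\int_{z/2}^z(n_k^2+n_{k+1}^2)\frac{\mathrm ds}s$. Therefore
\begin{equation}\label{nk}
\int\Lambda^2n_k^2\,\frac{\mathrm dz}z\le\|g\|_X^2\quad(k\le4),\qquad \Lambda n_k\lesssim\|g\|_X\quad(k\le3),
\end{equation}
and $\Lambda n_0\to0$ as $z\to\infty$. We claim that
\begin{equation}\label{radial}
|g_k|+|r\partial_rg_k|\lesssim n_ke^{-\eta/8},\qquad |\tau_k|\lesssim n_k/\Lambda,\quad\text{where }\tau_k=\ep\,\partial_rg_k(\ep+,z).
\end{equation}
Indeed, the identity $r\partial_rg_k=-\int_r^\infty\Delta'g_k\,s\dd s$ and the Cauchy--Schwarz inequality give the bound for $r\partial_rg_k$. Integrating from infinity, we get the bound for $g_k$ when $\eta\ge1$. For $\eta\le1$ we integrate from the wall and find $|r\partial_rg_k-\tau_k|\lesssim n_k\sqrt\eta$. Thus $|g_k-\tau_k\log(r/\ep)|\lesssim n_k$ there. Taking $\eta=1$ gives $|\tau_k|\Lambda\lesssim n_k$, and then $|g_k|\lesssim n_k$ for all $\eta\le1$.

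\smallskip
\noindent\textbf{Step 3. The fixed point.}
The function $E(\eta)$ solves the heat equation. Hence $h^0+g$ satisfies \eqref{h-eq} provided that
\begin{equation}\label{g-eq}
\alpha g_z-\Delta'g=\theta(z-2)F^0+\varrho\big[\NN(g,h^0)-rh^0_r\,\A g_z+\NN(g,g)\big],
\end{equation}
where $F^0=\varrho\,\NN(h^0,h^0)+\Lambda'\Lambda^{-2}E(\eta)$. By \eqref{h0}, for $k\le4$,
\[
|z^k\partial_z^kF^0|\lesssim z^{-1}\Lambda^{-2}(1+E(\eta))e^{-\eta/2},\qquad\text{so}\quad
\|\theta(z-2)F^0\|_Y^2\lesssim\int_2^\infty\frac{\mathrm dz}{z\Lambda^2}\lesssim\frac1\ell .
\]
Let $g,\tilde g\in X$, and let $k$ be $h^0$ or $\tilde g$. By Leibniz' rule, \eqref{radial} and the $L^2$ bound for $\A$,
\[
\|\NN(g,k)\|_Y^2\lesssim\sum_{i+j\le4}\int\Lambda^2n_i^2\,\|z^j\partial_z^{j+1}k\|^2_{L^2(\R^2)}\dd z .
\]
For $k=h^0$ the last factor is $O(z^{-1}\ell^{-2})$ by \eqref{h0}. For $k=\tilde g$ and $j\le2$ it is $O(z^{-1}\ell^{-2}\|\tilde g\|_X^2)$ by \eqref{nk} and \eqref{radial}. For $j\ge3$ we use $n_i\lesssim\|g\|_X/\ell$ instead. The term $rh_r^0\A g_z$ is estimated directly by \eqref{h0}. Altogether,
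\[
\|\NN(g,h^0)\|_Y+\|rh^0_r\A g_z\|_Y\lesssim\ell^{-1}\|g\|_X,\qquad \|\NN(g,\tilde g)\|_Y\lesssim\ell^{-1}\|g\|_X\|\tilde g\|_X .
\]
By Step 1 and the contraction principle, \eqref{g-eq} has a solution with $\|g\|_X\lesssim\delta$. We set $h=\theta(z-1)h^0+g$ and $\omega=C\Lambda n_0$. All the assertions follow from \eqref{h0}, \eqref{nk} and \eqref{radial}.
\end{proof}

\section{The Oseen problem with a degenerate drift}

We introduce the weights
\[
d=(1+r^4+z^2)^{1/2},\qquad M=1+\frac{\log d}{2\ell},\qquad \beta(r)=M|_{z=r^2}=1+\frac{\log(1+2r^4)}{4\ell},
\]
and the drift
\[
b=1\quad\text{for }z\le r^2,\qquad b=\beta/M\quad\text{for }z\ge r^2 .
\]
They satisfy $\beta\lesssim M$ and
\begin{equation}\label{weights}
\frac1M\le b\le1,\qquad |b_z|\le\frac b{\ell d},\qquad |\nabla'^{\,i}\partial_z^kM|\lesssim\ell^{-1}d^{-i/2-k}\quad(1\le i+k\le2).
\end{equation}
Let $\hat F(x',\xi)$ be the unitary Fourier transform in $z$, and let $\HH$ be the Hilbert transform, normalized as the multiplier $i\operatorname{sgn}\xi$. For $F\in H^1(\R^3)$ put
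\[
[F]^2=\int|\xi||\hat F|^2\dd\xi\dd x'=\frac1{2\pi}\iiint\frac{|F(x',z)-F(x',s)|^2}{|z-s|^2}\dd z\dd s\dd x' .
\]
Then $|\int F_z\,S|\le[F][S]$ and $\int F_z\,\HH F=[F]^2$. We define
\[
\tn F=[F]+\|d^{-1/2}F\|,\qquad \|F\|_V=\|\nabla F\|+[\sqrt b\,F],\qquad \EE(F)=\|\nabla F\|+\delta\|F\|_V .
\]
Since $b=1$ for $|z|\le r^2$, the Hardy inequality of Lemma \ref{L-Hardy} gives
\begin{equation}\label{HardyV}
\|d^{-1/2}F\|+\tn{\sqrt b\,F}\lesssim\|F\|_V .
\end{equation}
We apply \eqref{L4} to $M^{-1/2}F=(Mb)^{-1/2}\sqrt bF$, and use \eqref{mult} with $c=(Mb)^{-1/2}\le1$. This yields
\begin{equation}\label{L4V}
\|M^{-1/2}F\|_{L^4}^2\lesssim\EE(F)\,\|F\|_V .
\end{equation}

Let $\DD$ be the set of smooth solenoidal meridional fields with compact support in $\Omega_\ep$. Let $V\subset L^6$ be its completion under $\|\cdot\|_V$; this norm is equivalent to a Hilbert norm. For $\bb f\in\DD$, the stream function is locally constant outside $\operatorname{supp}\bb f$ and vanishes on the axis. Since $K_\ep$ is connected and meets the axis, $\A\bb f$ has compact support in $\Omega_\ep$. Hence $T_c\DD\subset\DD$, and $T_{M^{\pm2}}$ are bijections of $\DD$. By \eqref{T},
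\[
T_{M^{\pm2}}\bb f=M^{\pm2}\bb f^\pm,\qquad \bb f^\pm=\bb f\pm2\A\bb f\;\bb n,\qquad \bb n=M^{-1}(rM_r\bb e-rM_z\bb e_r).
\]

\begin{lemma}\label{L-conj}
For $\bb f\in\DD$ we have $\|\nabla\A\bb f\|\le\|\nabla\bb f\|$, $\|\A\bb f\|_V\lesssim\|\bb f\|_V$, and
\begin{equation}\label{conj}
\|\bb f^\pm-\bb f\|_V+\|M^{\mp2}\nabla T_{M^{\pm2}}\bb f-\nabla\bb f\|+\|T_{M^{\pm2}}\bb f-\bb f\|_{H^1(B_{R_0})}\lesssim\ell^{-1}\|\bb f\|_V .
\end{equation}
\end{lemma}

\begin{proof}
The first bound is Minkowski's inequality. For $0<t<1$ let $c_t=(b(r/t,z)/b(r,z))^{1/2}$. For $z\ge0$ we have $b=\min\{1,\beta/M\}$, where $M$ increases with $r$ and $\beta(r/t)\le\beta(r)+\log(1/t)$. Hence $c_t^2\le\log(e/t)$. Also $d\,|\partial_zc_t|\le c_t$ by \eqref{weights}. A change of variables, \eqref{mult} and \eqref{HardyV} give
\[
[\sqrt b\,\A\bb f]\le\int_0^1[c_t\sqrt b\,f^z]\dd t\lesssim\|\bb f\|_V .
\]
Next, $|\bb n|+d^{1/2}|\nabla\bb n|+d\,|\bb n_z|\lesssim\ell^{-1}$ by \eqref{weights}. So \eqref{mult} and \eqref{HardyV} bound the first term in \eqref{conj}. The other two follow from $|\nabla M|\lesssim\ell^{-1}d^{-1/2}$, from \eqref{HardyV}, and from $M=1+O(\ell^{-1})$ on $B_{R_0}$.
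\end{proof}

Define $\mathcal L_0:V\to V^*$ by
\[
\langle\mathcal L_0\bb f,\bb\varphi\rangle=\int\nabla\bb f:\nabla\bb\varphi\dd x+\int\partial_z(\sqrt b\,\bb f)\cdot\sqrt b\,\bb\varphi\dd x .
\]
It is bounded, and $\langle\mathcal L_0\bb f,\bb f\rangle=\|\nabla\bb f\|^2$.

\begin{proposition}\label{P-L0}
The operator $\mathcal L_0$ is an isomorphism, and $\|\bb f\|_V\lesssim\|\mathcal L_0\bb f\|_{V^*}$.
\end{proposition}

\begin{proof}
If $\bb\varphi\in V$ annihilates the range of $\mathcal L_0$, then $\|\nabla\bb\varphi\|^2=\langle\mathcal L_0\bb\varphi,\bb\varphi\rangle=0$. Thus the range is dense, and it suffices to prove the estimate for $\bb f\in\DD$. Write $\bb F=\sqrt b\,\bb f$ and $F'=\sqrt b\,\A\bb f$.

\smallskip
\noindent\textbf{Step 1. Cut-off functions.}
We call a scalar or vector function $c$ \emph{negligible} if $|c|+d|c_z|\lesssim\delta+\bb1_{B_{2R_0}}$. For such a function,
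\begin{equation}\label{negl}
\tn{c\,\bb F}+\tn{c\,F'}\lesssim\EE(\bb f),\qquad \Big|\int\bb F_z\,c\,S\dd x\Big|\lesssim\EE(\bb f)\,\tn S\quad(S\in H^1).
\end{equation}
To see this, split $c$ by a cut-off which equals $1$ on $B_{2R_0}$ and is supported in $B_{3R_0}$. For the outer part use \eqref{mult}. For the inner part use $[P]^2\le\|P\|\,\|P_z\|$ and Sobolev's inequality. This gives the first bound. The second follows by writing $c\bb F_z=(c\bb F)_z-c_z\bb F$.

Let $\zeta=\theta(|x|/R_0-1)$. Let $\chi=\theta(\delta\log(z/r^2))$ for $z>0$, and $\chi=0$ for $z\le0$. Then $\chi=0$ for $z\le r^2$, and $\chi=1$ on the set $z\ge e^{\sqrt\ell}r^2$, which is a neighborhood of $\mathcal C_\ep$. The functions
\[
\kappa_0=\zeta(1-\chi),\qquad \kappa_1=\zeta\chi
\]
are smooth. On the support of $\zeta$, the gradient of $\chi$ vanishes outside
\[
\mathcal R=\{z\ge3,\ e^{-\sqrt\ell}z\le r^2\le z\}.
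\]
On $\mathcal R$ we have $d\sim z$, and $(r\partial_r)^i(z\partial_z)^k\chi=O(\delta)$ for $1\le i+k\le2$.

Fix $j\in\{0,1\}$ and put
\[
\kappa=\kappa_j,\qquad \bb k^\pm=r\kappa_r\bb e-r\kappa_z\bb e_r\pm\tfrac j2\kappa\,\bb n,\qquad m=\sqrt b\,(M/\beta)^{j/2}.
\]
If $j=1$, then $m=1$ on $\operatorname{supp}\kappa$. If $j=0$, then $z\le e^{\sqrt\ell}r^2$ on $\operatorname{supp}\kappa$, so that $m=\sqrt b=1+O(\delta)$ there. Consequently the functions $(m^{\pm1}-1)\kappa$ and $m^{\pm1}\bb k^\pm$ are negligible. Moreover,
\begin{equation}\label{kappa}
d|\kappa_z|\lesssim\delta+\bb1_{B_{2R_0}},\qquad |\nabla\kappa|+|\nabla\bb k^\pm|\lesssim q:=d^{-1/2}+\delta r^{-1}\bb1_{\mathcal R}.
\end{equation}

\smallskip
\noindent\textbf{Step 2. The test fields.}
The operator $\HH$ commutes with $\A$ and with derivatives. Set
\begin{align*}
\bb g&=T_{\kappa M^{-j/2}}\bb f=M^{-j/2}(\kappa\bb f+\A\bb f\;\bb k^-),\qquad \A\bb g=\kappa M^{-j/2}\A\bb f,\\
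\bb\varphi&=T_{\kappa M^{j/2}}\HH\bb g=M^{j/2}(\kappa\,\HH\bb g+\HH\A\bb g\;\bb k^+).
\end{align*}
The function $\A\bb\varphi=\kappa M^{j/2}\HH\A\bb g$ vanishes near $K_\ep$. For $j=0$ this holds because $\kappa$ does. For $j=1$, the function $\A\bb g$ has compact support in $\{z\ge3,\ r>\ep\}$. Hence $\HH\A\bb g$ vanishes near the whole cylinder $\{r\le\ep\}$, while $\kappa$ vanishes near $\mathcal B$. Furthermore, $\HH\bb g$ and $\HH\A\bb g$ have bounded support in $x'$ and are $O(1/|z|)$ together with their derivatives. Therefore the fields $T_{\theta(2-|z|/n)}\bb\varphi\in\DD$ converge to $\bb\varphi$ in $H^1$ as $n\to\infty$, and $\bb\varphi\in V$.

Let $N(P)=\|M^{j/2}\nabla P\|+[\beta^{j/2}P]$. We have
\begin{equation}\label{gF}
\beta^{j/2}\bb g=m^{-1}(\kappa\bb F+F'\bb k^-),\qquad \beta^{j/2}\A\bb g=m^{-1}\kappa F' .
\end{equation}
So \eqref{kappa}, \eqref{mult} and Lemmas \ref{L-conj} and \ref{L-Hardy} give $N(\bb g)+N(\A\bb g)\lesssim\|\bb f\|_V$.

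For fixed $r$, the weight $M$ is even and increasing in $|z|$, and $M(r,z)\le M(r,s)\log(e|z/s|)$ for $0<|s|\le|z|$. Hence it is an $A_2$ weight on $\R$, uniformly in $r$ and $\ep$. The Hilbert transform is bounded on $L^2$ with an $A_2$ weight, and its norm depends only on the $A_2$ constant \cite{HMW73}. Since $\beta$ is independent of $z$, we get $N(\HH\bb g)+N(\HH\A\bb g)\lesssim\|\bb f\|_V$.

Put $\bb S=\beta^{j/2}\HH\bb g$ and $S'=\beta^{j/2}\HH\A\bb g$, so that
\begin{equation}\label{phiS}
\sqrt b\,\bb\varphi=m(\kappa\bb S+S'\bb k^+).
\end{equation}
Lemma \ref{L-Hardy} with the weight $M^j$, together with \eqref{kappa} and \eqref{mult}, now yields
\[
\tn{\bb S}+\tn{S'}+\|\bb\varphi\|_V\lesssim\|\bb f\|_V .
\]

\smallskip
\noindent\textbf{Step 3. The estimate.}
Let $\approx$ denote equality up to $O(\EE(\bb f)\|\bb f\|_V)$. By \eqref{gF} and \eqref{negl}, $[\beta^{j/2}\bb g-\kappa\bb F]\lesssim\EE(\bb f)$. Using also \eqref{phiS} and \eqref{kappa}, we find
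\[
\langle\mathcal L_0\bb f,\bb\varphi\rangle\approx\int\bb F_z\cdot\kappa\bb S\approx\int(\kappa\bb F)_z\cdot\bb S\approx\int(\beta^{j/2}\bb g)_z\cdot\bb S=[\beta^{j/2}\bb g]^2\approx[\kappa\bb F]^2 .
\]
This holds for $\kappa=\kappa_0$ and for $\kappa=\kappa_1$. The remaining function $1-\kappa_0-\kappa_1=1-\zeta$ is negligible. Hence $[\bb F]^2\lesssim(\|\mathcal L_0\bb f\|_{V^*}+\EE(\bb f))\|\bb f\|_V$. Since $\delta$ is small, it follows that
\[
\|\bb f\|_V\lesssim\|\mathcal L_0\bb f\|_{V^*}+\|\nabla\bb f\|.
\]
Finally $\|\nabla\bb f\|^2\le\|\mathcal L_0\bb f\|_{V^*}\|\bb f\|_V$, and Young's inequality completes the proof.
\end{proof}

\section{The approximate flow and the linearization around it}

\subsection{Construction of the approximate flow}
Let $h$ be as in Proposition \ref{P-h} and $w=1-h$. The displacement of the stream by the boundary layer is described by the potential field
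\[
\nabla\Phi(x)=\frac1{4\pi}\int\frac{x-y}{|x-y|^3}\,h_z(y)\dd y,\qquad \Delta\Phi=h_z .
\]

\begin{lemma}\label{L-Phi}
We have $|\nabla\partial_z^k\Phi|\lesssim\ell^{-1}\langle x\rangle^{-k}d^{-1/2}$ for $k=0,1,2$, and $|\partial_z^k\Phi|\lesssim\ell^{-1}\langle x\rangle^{1/4-k}$ for $k=1,2$.
\end{lemma}

\begin{proof}
Fix $x$ and let $R=\langle x\rangle$. Split $h_z=Q^{\rm in}+Q^{\rm out}$, where $Q^{\rm out}(y)=\theta(4|y-x|/R-1)h_z(y)$. By \eqref{h1}, $\int_{B_t}|h_z|\lesssim t/\ell$ for all $t>0$. Hence the integral defining $\nabla\Phi$ converges, and $Q^{\rm out}$ contributes $O(\ell^{-1}R^{-n})$ to the derivatives of $\Phi$ of order $n=1,2,3$ at $x$. This suffices because $d\lesssim R^2$.

On the support of $Q^{\rm in}$ we have $\langle y\rangle\sim R$ and $y_3\ge1$. So $\eta(y)\gtrsim|y'|^2/R$ and $R/y_3\lesssim1+\sqrt{\eta(y)}$ there. By \eqref{h1}, for some $c>0$,
\[
|\partial_z^kQ^{\rm in}(y)|\lesssim\ell^{-1}R^{-1-k}\,(|y'|^2/R)^{-1/4}e^{-c|y'|^2/R},\qquad k\le2 .
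\]
We put the derivatives $\partial_z^k$ on $Q^{\rm in}$ and integrate first over $|y_3-z|\le R$, using
\[
\int|x-y|^{-2}\dd y_3\lesssim|x'-y'|^{-1},\qquad \int|x-y|^{-1}\dd y_3\lesssim R^{1/2}|x'-y'|^{-1/2}.
\]
The remaining integrals over $y'$ are $O(R\,(R+r^2)^{-1/2})$ and $O(R^{5/4})$, respectively. Since $R+r^2\gtrsim d$, the lemma follows.
\end{proof}

Integrating $\Delta\Phi=h_z$ over discs, we obtain
\begin{equation}\label{Phir}
\nabla'\Phi=x'\A(h_z-\Phi_{zz}),\qquad |\nabla'\nabla'\Phi|\lesssim|h_z-\Phi_{zz}|+|\A(h_z-\Phi_{zz})| .
\end{equation}
The solenoidal field $\bb W_0=w\,\bb e+\nabla\Phi$ can therefore be written as
\[
\bb W_0=(w\,\bb e+r\A h_z\,\bb e_r)+\bb Z_0,\qquad \bb Z_0=\Phi_z\,\bb e-r\A\Phi_{zz}\,\bb e_r .
\]
The field in parentheses vanishes on $\mathcal C_\ep$, and $\bb Z_0$ is solenoidal. We remove $\bb Z_0$ near the tail, and then the whole field near the nose, by setting
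\[
\bb Z=T_{\theta(2-r)\theta(z)}\bb Z_0,\qquad \bb W_1=\bb W_0-\bb Z,\qquad \bb G_\ep=T_\sigma\bb W_1,\qquad \bb W=\bb W_1-\bb G_\ep .
\]
Then $\bb W_1$ and $\A\bb W_1$ vanish on $\mathcal C_\ep$. Hence $\bb W=T_{1-\sigma}\bb W_1$ vanishes on $K_\ep$. It is a bounded Lipschitz solenoidal meridional field. With $\Sigma=\{r\le2,\ z\ge0\}$, Lemma \ref{L-Phi} gives
\begin{equation}\label{ZP}
|\bb Z|+|\nabla\bb Z|\lesssim\ell^{-1}\langle z\rangle^{-3/4}\bb1_\Sigma,\qquad \bb W_1=w\,\bb e+\bb P,\quad |\bb P|\lesssim\ell^{-1}d^{-1/2}.
\end{equation}
By \eqref{h2}, $\|\nabla'h\|_{L^2(\R^2)}^2\lesssim\Lambda^{-2}\int_\ep^\infty e^{-\eta/4}\frac{\mathrm dr}r\lesssim\ell^{-1}$. Together with \eqref{h1}, \eqref{Phir} and Lemma \ref{L-Phi}, this shows that
\begin{equation}\label{Gep}
\|\bb W_1-\bb e\|_{H^1(B_{R_0})}+\|\bb G_\ep-\bb G\|_{H^1}\lesssim\delta,\qquad \operatorname{supp}\bb G_\ep\subset B_{R_0}.
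\end{equation}

In the sequel, for $\bb f,\bb\varphi\in\DD$ we always write
\[
\bb v=T_{M^{-2}}\bb f=M^{-2}\bb f^-,\qquad \bb\psi=T_{M^2}\bb\varphi=M^2\bb\varphi^+ .
\]
All the estimates below extend to $\bb f,\bb\varphi\in V$ by continuity. The weak form of \eqref{NS} is expressed by
\[
\mathfrak r(\bb u,\bb\psi)=\int\nabla\bb u:\nabla\bb\psi\dd x+\ft(\bb u,\bb u,\bb\psi).
\]

\begin{proposition}\label{P-res}
We have $|\mathfrak r(\bb W,\bb\psi)|\lesssim\EE(\bb\varphi)$.
\end{proposition}

\begin{proof}
By \eqref{Gep} and \eqref{conj},
\[
|\mathfrak r(\bb W,\bb\psi)-\mathfrak r(\bb W_1,\bb\psi)|\lesssim\|\bb\psi\|_{H^1(B_{R_0})}\lesssim\EE(\bb\varphi).
\]
The fields $\bb W_0$ and $\bb W_1$ are uniformly bounded. Writing the nonlinear term in divergence form and using \eqref{ZP} and $M\le1+\log d$, we get
\[
|\mathfrak r(\bb W_1,\bb\psi)-\mathfrak r(\bb W_0,\bb\psi)|\lesssim\big\|M^2(|\bb Z|+|\nabla\bb Z|)\big\|\,\|M^{-2}\nabla\bb\psi\|\lesssim\ell^{-1}\|\bb\varphi\|_V .
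\]
It remains to treat $\bb W_0$. Its vorticity is $h_r\,\bb e\times\bb e_r$, and $wh_r\bb e_r+wh_z\bb e$ is a gradient. So, modulo gradients and by \eqref{Phir},
\[
\bb W_0\cdot\nabla\bb W_0\equiv h_r(w+\Phi_z)\bb e_r-h_r\Phi_r\bb e\equiv-\big(h_z-\NN(h,h)-rh_r\A\Phi_{zz}\big)\bb e+\Phi_zh_r\bb e_r .
\]
Using $\psi^r=-r\partial_z(M^2\A\bb\varphi)$, we obtain $\mathfrak r(\bb W_0,\bb\psi)=I_1+I_2$, where
\begin{align*}
I_1&=-\int\big\{\nabla'h\cdot\nabla'\psi^z+(h_z-\NN(h,h))\psi^z\big\}\dd x,\\
I_2&=\int\big\{(h_{zz}+rh_r\A\Phi_{zz})\psi^z+\partial_z(\Phi_z\,rh_r)M^2\A\bb\varphi\big\}\dd x .
\end{align*}
The two coefficients in $I_2$ vanish for $z\le1$ and are $O(\ell^{-1}z^{-7/4}(1+E(\eta))e^{-\eta/8})$. After multiplication by $M^2d^{1/2}$ their $L^2$ norms are $O(\ell^{-1})$, because $d\lesssim z(1+\eta)$ for $z\ge1$. Hence \eqref{HardyV} gives $|I_2|\lesssim\ell^{-1}\|\bb\varphi\|_V$.

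On $\{z\le3\}$, the $L^2$ norms of $M^2\nabla'h$ and $M^2d^{1/2}(h_z-\NN(h,h))$ are $O(\delta)$. So this region contributes $O(\delta\|\bb\varphi\|_V)$ to $I_1$. On $\{z>3\}$ we integrate by parts in $x'$, and by \eqref{h-eq} the contribution is
\[
\int_{z>3}(1-\varrho)\,\NN(h,h)\,\psi^z\dd x .
\]
Here $|\NN(h,h)|\lesssim1/(z\Lambda)$ by \eqref{h2}. Where $\varrho\ne1$ we have $E(\eta)\ge\frac35\Lambda$. Thus $\eta\lesssim e^{-3\Lambda/5}$, and so $r^2\lesssim z^{2/5}$. By \eqref{wall1}, the integral is bounded by
\[
C\int_3^\infty z^{-3/5}(\log z)^2\Lambda^{-1/2}\|\nabla'\bb\varphi^+(\cdot,z)\|_{L^2(\R^2)}\dd z\lesssim\delta\|\bb\varphi\|_V .\qedhere
\]
\end{proof}

\subsection{The linearized operator}
Define $\mathcal L$ by
\[
\langle\mathcal L\bb f,\bb\varphi\rangle=\int\nabla\bb v:\nabla\bb\psi\dd x+\ft(\bb W_1,\bb v,\bb\psi)+\ft(\bb v,\bb W_1,\bb\psi).
\]

\begin{proposition}\label{P-L}
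We have $\|\mathcal L-\mathcal L_0\|_{V\to V^*}\lesssim\delta$. Consequently $\mathcal L:V\to V^*$ is an isomorphism, and $\|\bb f\|_V\lesssim\|\mathcal L\bb f\|_{V^*}$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Two small coefficients.}
Let $c=w-b$ or $c=rh_r$. We claim that
\begin{equation}\label{c-est}
|c|+d|c_z|\lesssim b/\ell\quad\text{for }r\ge1,\qquad |c|\lesssim\ell^{-1}\log(4/r)\,\bb1_\Sigma\quad\text{for }r\le2 .
\end{equation}
For $z\ge\max\{1,r^2\}$ we have $2\ell M=\Lambda+O(1)$. Hence $\Lambda^{-1}\lesssim b/\ell$ for all $z\ge1$. The bounds for $rh_r$ and for $c_z$ then follow from \eqref{h1}, \eqref{h2} and \eqref{weights}. It remains to bound $w-b=1-b-h$ itself.

If $z\le r^2$, then $w-b=-h=O(\ell^{-1})$ by \eqref{h1}. If $r^2\le z\le2$, then $1-b=O(\ell^{-1})$ and $|h|\lesssim\ell^{-1}\log(4/r)$. If $r\le\ep$ and $z\ge0$, then $|w-b|\le1\le\ell^{-1}\log(1/r)$. Finally let $z\ge\max\{2,r^2\}$ and $r\ge\ep$. Then \eqref{h3} and the definition of $b$ give
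\[
w=\frac{2\ell+2\log r+O(1)}\Lambda,\qquad b=\frac{2\ell+2\max\{\log r,0\}+O(1)}\Lambda .
\]
This proves \eqref{c-est}.

We deduce that if $S$ vanishes on $\mathcal C_\ep$ and $|S|$ is axisymmetric, then
\begin{equation}\label{key}
\Big|\int c\,F_z\,S\dd x\Big|\lesssim\delta\,\|F\|_V\|S\|_V .
\end{equation}
Indeed, split $c$ by $\theta(r-1)$. By \eqref{c-est} and \eqref{wall2}, the inner part contributes $O(\ell^{-1}\ell^{1/2}\|\nabla F\|\,\|\nabla S\|)$. The outer part equals $b\tilde c$ with $|\tilde c|+d|\tilde c_z|\lesssim\ell^{-1}$. Its contribution is
\[
\int(\sqrt bF)_z\,\tilde c\sqrt b\,S\dd x-\frac12\int\tilde c\,b_zFS\dd x,
\]
which is $O(\ell^{-1}\|F\|_V\|S\|_V)$ by \eqref{mult} and \eqref{HardyV}.

\smallskip
\noindent\textbf{Step 2. Comparison with $\mathcal L_0$.}
Let $\approx$ now denote equality up to $O(\delta\|\bb f\|_V\|\bb\varphi\|_V)$. By \eqref{conj}, $\int\nabla\bb v:\nabla\bb\psi\approx\int\nabla\bb f:\nabla\bb\varphi$. By \eqref{ZP} and \eqref{HardyV},
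\[
\ft(\bb P,\bb v,\bb\psi)\approx0,\qquad \ft(\bb v,\bb P,\bb\psi)=-\ft(\bb v,\bb\psi,\bb P)\approx0 .
\]
Three terms remain:
\[
\int w\,\bb v_z\cdot\bb\psi\dd x-\int h_rv^r\psi^z\dd x-\int h_zv^z\psi^z\dd x .
\]
When $\partial_z$ falls on $M$ or $b$, the resulting term is $\approx0$ by \eqref{weights} and \eqref{HardyV}. Therefore \eqref{key} and \eqref{conj} give
\[
\int w\,\bb v_z\cdot\bb\psi\approx\int w\,\bb f^-_z\cdot\bb\varphi^+\approx\int b\,\bb f^-_z\cdot\bb\varphi^+\approx\int(\sqrt b\,\bb f)_z\cdot\sqrt b\,\bb\varphi .
\]
Since $v^r=-r\partial_z(M^{-2}\A\bb f)$, \eqref{key} and Lemma \ref{L-conj} also give
\[
-\int h_rv^r\psi^z\approx\int rh_r\,(\A\bb f)_z\;\bb\varphi^+\!\cdot\bb e\approx0 .
\]
In the last term $|v^z\psi^z|\le|\bb f^-||\bb\varphi^+|$. We have $|h_z|\lesssim1/(\ell d)$ for $z\ge2$, and $\|h_z\|_{L^{3/2}(z\le2)}\lesssim\ell^{-1}$. So this term is $\approx0$ by \eqref{HardyV} and Sobolev's inequality. This proves the first assertion. The second follows from Proposition \ref{P-L0}.
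\end{proof}

\section{Existence and behavior at large distance}

\begin{proof}[Proof of Theorem \ref{TH1}]
For $\bb f\in V$ define $\mathcal F$, $\mathcal G\bb f$ and $\mathcal Q(\bb f)$ in $V^*$ by
\begin{gather*}
\langle\mathcal F,\bb\varphi\rangle=\mathfrak r(\bb W,\bb\psi),\qquad
\langle\mathcal Q(\bb f),\bb\varphi\rangle=\ft(\bb v,\bb v,\bb\psi),\\
\langle\mathcal G\bb f,\bb\varphi\rangle=-\ft(\bb G_\ep,\bb v,\bb\psi)-\ft(\bb v,\bb G_\ep,\bb\psi).
\end{gather*}
The identity $\mathfrak r(\bb W+\bb v,\bb\psi)=0$ for all $\bb\psi\in\DD$ is the case $t=1$ of
\begin{equation}\label{homotopy}
\mathcal L\bb f+t\big(\mathcal F+\mathcal G\bb f+\mathcal Q(\bb f)\big)=0,\qquad 0\le t\le1 .
\end{equation}

\smallskip
\noindent\textbf{Step 1. Estimates of $\mathcal G$ and $\mathcal Q$.}
The form $\ft$, restricted to $B_{R_0}$, is bounded on $H^1(B_{R_0})$, and $\ft(\bb G,\bb f,\bb f)=0$. So \eqref{Gep}, \eqref{conj} and \eqref{Hopf} imply
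\begin{equation}\label{G-est}
\|\mathcal G\bb f\|_{V^*}\lesssim\EE(\bb f),\qquad |\langle\mathcal G\bb f,\bb f\rangle|\le\tfrac12\|\nabla\bb f\|^2+C\delta\|\bb f\|_V^2 .
\end{equation}
For any field $\bb S$, H\"older's inequality, \eqref{L4V} and \eqref{conj} give
\[
|\ft(\bb v,\bb v,M^2\bb S)|\le\|M^{-1}\bb f^-\|_{L^4}\|M^2\nabla\bb v\|\,\|M^{-1}\bb S\|_{L^4}\lesssim\EE(\bb f)^{3/2}\|\bb f\|_V^{1/2}\|\bb S\|_V .
\]
We apply this with $\bb S=\bb\varphi^+$ and with $\bb S=\bb f^+-\bb f^-$. Since $M^2\bb f^-=M^4\bb v$, we also have
\[
|\ft(\bb v,\bb v,M^2\bb f^-)|=\frac12\Big|\int|\bb v|^2\,\bb v\cdot\nabla M^4\dd x\Big|\lesssim\ell^{-1}\|M^{-1}\bb f^-\|_{L^4}^2\|d^{-1/2}\bb f^-\|.
\]
It follows that
\begin{equation}\label{Q-est}
\|\mathcal Q(\bb f)\|_{V^*}\lesssim\EE(\bb f)^{3/2}\|\bb f\|_V^{1/2},\qquad |\langle\mathcal Q(\bb f),\bb f\rangle|\lesssim\delta\|\bb f\|_V^3 .
\end{equation}

\smallskip
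\noindent\textbf{Step 2. Compactness.}
Move the derivative in each of the forms defining $\mathcal G\bb f$ and $\mathcal Q(\bb f)$ onto $\bb\psi$. We see that both depend continuously, in $V^*$, on $M^{-1}\bb f^-\in L^4$. The linear map $\bb f\mapsto M^{-1}\bb f^-$ is compact from $V$ to $L^4$. This follows from Rellich's theorem and \eqref{L4V}, because the extra factor $M^{-1/2}$ tends to zero at infinity. Hence $\mathcal G$ and $\mathcal Q$ are continuous compact maps.

\smallskip
\noindent\textbf{Step 3. The degree argument.}
Let $\bb f$ solve \eqref{homotopy} with $\|\bb f\|_V=\rho$, and suppose that $\delta(1+\rho)^3\le1$. We test \eqref{homotopy} with $\bb f$. Propositions \ref{P-res} and \ref{P-L}, \eqref{G-est} and \eqref{Q-est} give
\[
\|\nabla\bb f\|^2\le\tfrac12\|\nabla\bb f\|^2+C\|\nabla\bb f\|+C\delta(1+\rho)^3 .
\]
Thus $\EE(\bb f)\le C$. The same results then show that
\[
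\rho\le C\|\mathcal L\bb f\|_{V^*}\le C_1(1+\rho^{1/2}),
\]
where $C_1$ depends only on $\sigma$. We now fix $\rho>C_1(1+\rho^{1/2})$, and take $\ep$ so small that $\delta(1+\rho)^3\le1$. Then \eqref{homotopy} has no solution on the sphere $\|\bb f\|_V=\rho$. We apply $\mathcal L^{-1}$ and use the homotopy invariance of the Leray--Schauder degree. This gives a solution $\bb f$ for $t=1$.

The field $\bb u=\bb W+\bb v$ belongs to $H^1_{\rm loc}(\R^3)$, is solenoidal and meridional, and vanishes on $K_\ep$. Average an arbitrary solenoidal field in $C_0^\infty(\Omega_\ep)$ over the group $O(2)$ acting in $x'$. The result lies in $\DD$, and the value of $\mathfrak r(\bb u,\cdot)$ is unchanged. So $\bb u$ is a weak solution in $\Omega_\ep$. De Rham's theorem provides the pressure, and Lemma \ref{L-reg} gives the smoothness. The condition at infinity follows from \eqref{profile}, which is proved next.
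\end{proof}

\begin{proof}[Proof of Theorem \ref{TH2}]
In this proof $\ep$ is fixed, and the constants may depend on it. Then $M\sim\log|x|$ for large $|x|$. By \eqref{conj} and Sobolev's inequality, $M^2\nabla\bb v\in L^2$ and $M^2\bb v\in L^6$. Hence, on the ball $B$ of radius $5$ centered at $x$,
\begin{equation}\label{v-loc}
\|\bb v\|_{L^6(B)}+\|\nabla\bb v\|_{L^2(B)}=o\big((\log|x|)^{-2}\big),\qquad|x|\to\infty .
\end{equation}
The field $\bb W$ is bounded and Lipschitz. So Lemma \ref{L-reg} shows that $\bb u$, and therefore $\bb v$, is Lipschitz outside a large ball. Interpolating with \eqref{v-loc}, we get
\[
|\bb v(x)|\lesssim\|\bb v\|_{L^6(B)}^{2/3}=o\big((\log|x|)^{-4/3}\big).
\]
Outside $B_{R_0}$ we have $\bb u=(1-h)\bb e+\bb P+\bb v$, and $\bb P=O(|x|^{-1/2})$. If $z\ge|x|^{1/2}$, then \eqref{h3} gives $h-h^0=o(1/\log|x|)$. If $0<z\le|x|^{1/2}$, then $h$ and $E(\eta)/\Lambda$ are both exponentially small in $|x|$. This proves \eqref{profile}.

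Let $z_0$ be large and put $\tau_0=-\ep h_r(\ep+,z_0)$. The field $\bb U=\tau_0\log(r/\ep)\,\bb e$ is an exact Navier--Stokes flow which vanishes at $r=\ep$. Consider the set $D=\{\ep<r<4,\ |z-z_0|<2\}$. By \eqref{h-eq} and \eqref{h2}, the functions $\Delta'h$, $h_z$ and $\partial_z(rh_r)$ are $O(1/z_0)$ on $D$. Hence $\|w\bb e-\bb U\|_{H^1(D)}=O(1/z_0)$. By Lemma \ref{L-Phi}, \eqref{Phir} and \eqref{ZP}, $\|\bb P\|_{H^1(D)}=O(z_0^{-1/2})$. So \eqref{v-loc} and Lemma \ref{L-reg} yield
\[
|\tau(z_0)-\tau_0|\lesssim\|\bb u-\bb U\|_{H^1(D)}=o\big((\log z_0)^{-2}\big).
\]
By \eqref{h3}, $\tau_0=2/\Lambda(z_0)+o(\Lambda(z_0)^{-2})$. Since $\Lambda=\log(4z/\ep^2)-\gamma+O(1/z)$, this proves \eqref{GL}. The friction force per unit length of the tail is $2\pi\tau$, which gives the formula for the drag.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Let $\sigma=\theta(2-|x-x_*|/s)$. Then $\bb G$ is bounded independently of $s$, so $\|\bb G\|_{L^3}\le Cs$ with an absolute constant $C$. By Sobolev's inequality,
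\[
|\ft(\bb v,\bb G,\bb v)|=|\ft(\bb v,\bb v,\bb G)|\le Cs\|\nabla\bb v\|^2 .
\]
For a small fixed $s$, this single function $\sigma$ satisfies \eqref{Hopf} for every nose contained in $\{|x-x_*|<s\}$. This applies to the nose $x_*+\ep\mathcal B_0$ when $\ep$ is small. Since $\ep_0$ depends only on $\sigma$, the corollary follows.
\end{proof}

\section{Appendix}

We use the notation of Section 3.

\begin{lemma}\label{L-mult}
For $F\in H^1(\R^3)$,
\begin{gather}
\tn{cF}\lesssim\sup(|c|+d|c_z|)\,\tn F,\label{mult}\\
\|F\|_{L^4}^2\lesssim\|\nabla'F\|\,[F].\label{L4}
\end{gather}
\end{lemma}

\begin{proof}
Assume that the supremum equals $1$, and fix $x'$. Since $|d_z|\le1$, we have $|c(z)-c(s)|\lesssim\min\{1,|z-s|/d(z)\}$. Therefore $\int|c(z)-c(s)|^2|z-s|^{-2}\dd s\lesssim1/d(z)$. Now \eqref{mult} follows from
\[
(cF)(z)-(cF)(s)=c(s)(F(z)-F(s))+(c(z)-c(s))F(z).
\]
The embeddings $\dot H^{1/2}(\R^2)\subset L^4$ and $\dot H^{1/4}(\R)\subset L^4$, together with Minkowski's inequality, give $\|F\|_{L^4}\lesssim\||\nabla'|^{1/2}|\partial_z|^{1/4}F\|$. The Cauchy--Schwarz inequality in Fourier variables then gives \eqref{L4}.
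\end{proof}

\begin{lemma}\label{L-Hardy}
Let $j\in\{0,1\}$ and $M^{j/2}F\in H^1(\R^3)$. Then
\[
\int\frac{M^j|F|^2}d\dd x\lesssim\int M^j|\nabla'F|^2\dd x+\int\beta^j\!\!\iint_{|z|,|s|\le r^2}\!\frac{|F(x',z)-F(x',s)|^2}{|z-s|^2}\dd z\dd s\dd x' .
\]
If $|F|$ is axisymmetric, then $1/d$ may be replaced by $q^2$, with $q$ as in \eqref{kappa}.
\end{lemma}

\begin{proof}
By density we may assume that $F$ has compact support. For $n\ge0$ let
\[
Q_n=\{r<2^{n+1},\ |z|<4^n\},\qquad S_n=Q_n\cap\{r>2^n\},\qquad A_n=Q_n\setminus Q_{n-2},
\]
where $Q_{-1}=Q_{-2}=\emptyset$. The sets $A_n$ cover $\R^3$ with bounded overlap. On $A_n$ we have $d\sim4^n$ and $M\sim M_n:=1+n/\ell$, and on $S_n$ also $\beta\sim M_n$. Put
\[
e_n=\int_{A_n}|\nabla'F|^2\dd x+\int_{2^n<r<2^{n+1}}\iint_{|z|,|s|<4^n}\frac{|F(x',z)-F(x',s)|^2}{|z-s|^2}\dd z\dd s\dd x' .
\]
Then $\sum M_n^je_n$ is bounded by a constant times the right-hand side of the lemma.

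Let $\bar F(z)$ be the mean of $F$ over the annulus $2^n<r<2^{n+1}$, and let $c_n$ be the mean of $F$ over $S_n$. Each horizontal section of $A_n$ is the disc $r<2^{n+1}$ or the annulus $2^{n-1}\le r<2^{n+1}$. Poincar\'e's inequality on these sections bounds $F-\bar F$ by the first term of $e_n$. Jensen's inequality bounds $\bar F-c_n$ by the second. Hence
\[
4^{-n}\int_{A_n}|F-c_n|^2\dd x\lesssim e_n .
\]
Since $S_{n-1}\subset A_n$ has volume $\sim4^{2n}$, we get $4^n|c_n-c_{n-1}|^2\lesssim e_n$. As $c_n=0$ for large $n$, and $M_n$ increases,
\[
2^nM_n^{j/2}|c_n|\lesssim\sum_{k>n}2^{n-k}(M_k^je_k)^{1/2}.
\]
Young's inequality gives $\sum4^nM_n^j|c_n|^2\lesssim\sum M_n^je_n$. This proves the first assertion.

Now let $|F|$ be axisymmetric, fix $z\ge3$, and let $D_z=\{x':r^2\le z\}$. On $D_z$ we have $d\sim z$ and $M\sim M(0,z)$. For $(x',z)\in\mathcal R$ we compare $|F(x',z)|$ with the values of $|F|$ at radii between $\sqrt z/2$ and $\sqrt z$. The Cauchy--Schwarz inequality gives
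\[
|F(x',z)|^2\lesssim\sqrt\ell\int_{D_z}|\nabla'F|^2\dd x'+\frac1z\int_{D_z}|F|^2\dd x' .
\]
The integral of $\delta^2r^{-2}$ over the section of $\mathcal R$ equals $\pi/\sqrt\ell$. So the second assertion follows from the first.
\end{proof}

\begin{lemma}\label{L-wall}
Let $S\in H^1(\R^3)$ vanish on $\mathcal C_\ep$, and let $|S|$ be axisymmetric. Then
\begin{gather}
|S(x',z)|^2\le\log(r/\ep)\,\|\nabla'S(\cdot,z)\|_{L^2(\R^2)}^2\qquad(r\ge\ep,\ z\ge2),\label{wall1}\\
\int_\Sigma\log^2(4/r)\,|S|^2\dd x\lesssim\ell\,\|\nabla S\|^2 .\label{wall2}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{wall1}, integrate $\partial_r|S|$ from the wall and use the Cauchy--Schwarz inequality. This also gives \eqref{wall2} for the part $z\ge2$ of $\Sigma$. On the part $0\le z\le2$ use the inequalities of H\"older and Sobolev.
\end{proof}

The last lemma is classical. It follows by bootstrapping the interior and boundary estimates for the Stokes system, applied first to each solution and then to their difference; see \cite[Sections IV.4, IV.5 and IX.5]{Ga11}.

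\begin{lemma}\label{L-reg}
An $H^1_{\rm loc}$ weak solution of the steady Navier--Stokes equations in three dimensions is smooth in the interior, and up to any smooth portion of the boundary on which it vanishes. Moreover, let $D'\subset D$ be concentric balls of radii $\frac12$ and $1$, or let
\[
D'=\{\ep<r<3,\ |z-z_0|<1\},\qquad D=\{\ep<r<4,\ |z-z_0|<2\}.
\]
Let $\bb u_1,\bb u_2\in H^1(D)$ be weak solutions, vanishing at $r=\ep$ in the second case. Then
\[
\|\bb u_1-\bb u_2\|_{C^1(\overline{D'})}\le C\|\bb u_1-\bb u_2\|_{H^1(D)},
\]
where $C$ depends only on $\ep$ and on a bound for the $H^1(D)$ norms of $\bb u_1$ and $\bb u_2$.
\end{lemma}

\end{document}
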